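# The critical Derrida–Retaux model converges to its Brownian representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duquesne and Shi showed that the continuous Derrida–Retaux branching process is obtained by erasing a conditioned Brownian path. That process is conjectured to be the scaling limit of the critical recursion $X_{n+1}=(X_n+X_n'-1)^+$. We prove this conjecture and extend their theorem to an invariance principle: the leaves of the discrete model encode a path that converges to the same Brownian path. On the way we prove the predicted profile $2^k\mathbf P(X_n=k)=4n^{-2}e^{-2k/n}+o(n^{-2})$, hence $\mathbf P(X_n>0)\sim4/n^2$. We also show that the convergence in the theorem of Duquesne and Shi holds almost surely.

## 1. Introduction

### 1.1 The continuous process

A *cell* is a pair $c=(x^+,x^-)\in\mathbb R_+^2$, of mass $|c|=x^++x^-$. It is viewed as a segment with a nucleus at distance $x^+$ from its left end. There are two operations on cells.

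* *Growing* for a time $s$ adds $s/2$ to both coordinates.
* *Cutting* at $z\in(0,|c|)$ replaces $c$ by $(z,0),(x^+-z,x^-)$ if $z\le x^+$, and by $(x^+,z-x^+),(0,|c|-z)$ otherwise.

A *population* $\mathbf c$ is a finite list of cells laid end to end. Its *zigzag* $Z_{\mathbf c}$ starts at $0$ and, for each cell in turn, has slope $+1$ for a time $x^+$ and then slope $-1$ for a time $x^-$. It is constant afterwards.

The *DR process* $(\mathbf c(t))_{0\le t<1}$ starts from one cell $(x^+,x^-)$ of mass $x$. Its cells grow and, independently, a cell of mass $y$ is cut at a uniform point at rate $2y/(1-t)^2$. We take it right-continuous. Let $\mathbf n_t$ be the number of cells, $\mathbf m_t$ the total mass, and $\mathcal T$ the completed genealogical tree, with time as the distance from the root. Put
$$H^t(s)=Z_{\mathbf c(t)}\big(2s/(1-t)\big).$$

**Theorem A** (Duquesne–Shi [10, Theorems 1.5 and 1.6, Proposition 1.7]). *There is a continuous random path $\mathbf H$, constant after a finite lifetime $\zeta$, such that in probability as $t\uparrow1$,*
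$$\|H^t-\mathbf H\|_\infty\to0,\qquad \tfrac12(1-t)\mathbf m_t\to\zeta,\qquad \tfrac12(1-t)^2\mathbf n_t\to\zeta .$$
*The path $\mathbf H$ consists of three independent pieces: a Brownian rise by $x^+$ of amplitude less than $1/2$, a Brownian excursion of height $1/2$, and a Brownian descent by $x^-$ of amplitude less than $1/2$. Almost surely, for every $t$, $Z_{\mathbf c(t)}$ is the $\frac12(1-t)$-erasure of $\mathbf H$.*

Rises, descents and erasure are defined in [10]. Our proofs use only the first sentence of Theorem A.

### 1.2 The discrete model and previous results

Take the ordered complete binary tree with leaves at height $0$ and root at height $n$. The leaves carry independent copies of a nonnegative integer random variable $X_0$. A vertex $v$ with children $v0,v1$ carries
$$X(v)=(X(v0)+X(v1)-1)^+ .$$
The value at the root is $X_n$. We assume throughout that
$$\mathbf P(X_0=1)<1,\qquad \mathbf E[X_02^{X_0}]=\mathbf E[2^{X_0}],\qquad \mathbf E[X_0^32^{X_0}]<\infty. \tag{H}$$
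The equality is the criticality condition of Collet, Eckmann, Glaser and Martin [7].

A vertex is *red* if it and all its ancestors have positive values. It is *open* if every strict ancestor $w$ has $X(w0)+X(w1)\ge1$. Red vertices are open.

It was predicted in [7, 8] that $\mathbf P(X_n>0)\sim4/n^2$, and in [8] that the law of $X_n$ has an exponential scaling profile. It was predicted in [3] that the open tree converges to $\mathcal T$. These conjectures are stated precisely in [9, Sections 2–5 and 7]. The best previous results known to us are the following.

* Under (H), Chen, Derrida, Hu, Lifshits and Shi [4] proved $\mathbf E[2^{X_n}]-1\asymp1/n$ and $\prod_{i<n}\mathbf E[2^{X_i}]\asymp n^2$.
* If $\mathbf E[z^{X_0}]<\infty$ for some $z>2$, Chen, Hu and Shi [5] proved $\mathbf P(X_n>0)=n^{-2+o(1)}$.
* Convergence to the DR process is known for related models, notably the exactly solvable continuous-time model of Hu, Mallein and Pain [11]. For the model above, [10] states it as unproved.

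### 1.3 Results

**Theorem 1.** *Under (H), uniformly in $k\ge1$,*
$$2^k\,\mathbf P(X_n=k)=\frac4{n^2}e^{-2k/n}+o(n^{-2}).$$
*Moreover $\mathbf P(X_n>0)\sim4/n^2$, $\mathbf E[X_n]\sim8/n^2$, $\mathbf E[2^{X_n}]-1\sim2/n$, and $\mathbf P(X_n=k\mid X_n>0)\to2^{-k}$.*

The exponent $3$ in (H) cannot be lowered. For critical laws with $\mathbf P(X_0=k)\sim c2^{-k}k^{-\alpha}$ and $2<\alpha<4$, one has $\prod_{i<n}\mathbf E[2^{X_i}]\asymp n^{\alpha-2}$ by [6].

We now attach to each red vertex $v$ a cell of mass $X(v)$, starting from a given cell at the root. Grow the cell of $v$ for one unit of time, so that its mass becomes $X(v0)+X(v1)$. If only one child is positive, it inherits this cell. Otherwise cut the cell at $X(v0)$ and give the two pieces to $v0$ and $v1$.

Let $\Pi_{n,j}$ be the resulting population at height $j$, with $N_{n,j}$ cells and total mass $M_{n,j}$. Let $O_{n,j}$ be the number of open vertices at height $j$. Put
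$$D_j=\frac{\mathbf E[(X_j^3-X_j)2^{X_j}]}{\mathbf E[2^{X_j}]},\qquad \kappa_j=\frac{\mathbf E[(X_j^3-X_j)2^{X_j}]}{\mathbf E[X_j^22^{X_j}]}.$$

**Theorem 2.** *Assume (H). Condition the tree of height $n$ on $X_n=k_n\ge1$, and give its root a cell $c_n$ of mass $k_n$, where $c_n/n\to(x^+,x^-)\in\mathbb R_+^2$. These trees can be coupled with a DR process started from $(x^+,x^-)$ so that the following hold.*

**(i)** *Almost surely, $(n^{-1}\Pi_{n,n-\lfloor nt\rfloor})_{0\le t<1}\to(\mathbf c(t))_{0\le t<1}$ in the Skorokhod topology on $[0,1)$.*

**(ii)** *The red tree and the open tree, with edges of length $1/n$, converge in probability to $\mathcal T$ in the Gromov–Hausdorff metric.*

**(iii)** *For every sequence $j=j_n=o(n)$, including $j=0$, in probability,*
$$\sup_{s\ge0}\Big|\frac1nZ_{\Pi_{n,j}}\Big(\frac{3n^2s}{\kappa_j}\Big)-\mathbf H(s)\Big|\to0,$$
$$\Big(\frac{\kappa_jM_{n,j}}{3n^2},\ \frac{D_jN_{n,j}}{3n^2},\ \frac{D_jO_{n,j}}{6n^2}\Big)\to(\zeta,\zeta,\zeta).$$

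By Theorem 1, $X_n$ is tight given $X_n>0$. So these limits also hold jointly in law conditionally on survival, with $x^\pm=0$. In that case $\mathbf H$ is a Brownian excursion of height $1/2$.

**Theorem 3.** *For every initial cell, the three limits in Theorem A hold almost surely.*

**Method and credit.** The main step (Section 3) shows that every subsequential scaling limit of the generating function yields an entire function of polynomial growth, which Liouville's theorem identifies. The limiting equation is a Laplace-transformed form of the coalescence equation of [3, 8]. The use of Liouville's theorem is in the spirit of Bennewitz's proof of the Borg–Marchenko theorem [1]. The recursion for $D_n$ and the estimates of Lemma 4 are essentially in [4, 7]; we include short proofs. The first-moment identity in Section 5 is a version of the open-path identity of [2].

Unless indicated otherwise, $c,C>0$ depend only on the law of $X_0$.

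## 2. The tilted law

Set $G_n=\mathbf E[2^{X_n}]$ and
$$q_n(k)=\frac{2^k\mathbf P(X_n=k)}{G_n},\quad r_n(k)=q_n(k)\mathbf 1_{k\ge1},\quad a_n=q_n(0),\quad \varepsilon_n=1-a_n,\quad \gamma_n=\frac2{1+a_n^2}.$$
The recursion gives $G_{n+1}=G_n^2/\gamma_n$ and
$$q_{n+1}(k)=\frac{\gamma_n}2(q_n*q_n)(k+1)+\gamma_na_n^2\mathbf 1_{k=0}. \tag{1}$$
For $\operatorname{Re}p\ge0$ let
$$\psi_n(p)=\sum_{k\ge0}q_n(k)(1+p)^{1-k}-1 .$$
Then (1) reads $1+\psi_{n+1}=\frac{\gamma_n}2[(1+\psi_n)^2+a_n^2(1-p^2)]$, that is,
$$\psi_{n+1}=\gamma_n\big(\psi_n+\tfrac12\psi_n^2-\tfrac12a_n^2p^2\big). \tag{2}$$

By (H) and induction, $q_n$ has a finite third moment and $\psi_n'(0)=0$. Thus $q_n$ has mean $1$. With $B_n=\sum_kk(k-1)q_n(k)$,
$$\psi_n(p)=\tfrac12B_np^2-\tfrac16D_np^3+o(|p|^3),\qquad \kappa_n=\frac{D_n}{B_n+1}.$$
Comparing coefficients in (2) gives
$$B_{n+1}=\gamma_n(B_n-a_n^2),\qquad D_{n+1}=\gamma_nD_n. \tag{3}$$
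Since $q_0\ne\delta_1$, we have $a_0>0$ and $D_0>0$. Also $D_n$ is nondecreasing. The bounds $|\psi_n'|\le2$ and $|\psi_n''|\le B_n$ give
$$|\psi_n(p)|\le\min\big(2|p|,\tfrac12B_n|p|^2\big). \tag{4}$$
Taking imaginary parts in (2) at $p=i\xi$, with $\xi$ real, yields the exact identity
$$\frac{\operatorname{Im}\psi_n(i\xi)}{D_n}=\frac{\operatorname{Im}\psi_0(i\xi)}{D_0}\prod_{j<n}\big(1+\operatorname{Re}\psi_j(i\xi)\big). \tag{5}$$
The first factor on the right is $\xi^3/6+o(|\xi|^3)$. We also record
$$a_np-\psi_n(p)=\sum_{k\ge1}r_n(k)\big(1-(1+p)^{1-k}\big), \tag{6}$$
$$\varepsilon_n-\tfrac12\varepsilon_n^2=1-\gamma_n^{-1}\le\log\gamma_n\le\gamma_n-1\le2\varepsilon_n. \tag{7}$$

**Lemma 4.** *For all $n\ge0$,*
$$a_n\ge c,\qquad D_n\asymp(n+1)^2,\qquad \varepsilon_n\le\frac C{n+1},\qquad B_n+1\asymp n+1 .$$

*Proof.* As $q_n$ has mean $1$, we have $\sum_{k\ge2}q_n(k)\le a_n$. Hence
$$a_{n+1}=\gamma_na_n(a_n+q_n(1))\ge\gamma_na_n\max(a_n,1-a_n).$$
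This is at least $a_n$ if $a_n\le1/3$, and at least $1/9$ otherwise. So $a_n\ge a_*:=\min(a_0,1/9)$.

By Cauchy–Schwarz, $B_n^2\le\sum_kk(k-1)^2q_n(k)\le D_n$. By (3), the positive numbers $b_n=B_n/D_n$ therefore satisfy
$$b_n-b_{n+1}=a_n^2/D_n\ge a_*^2b_n^2 .$$
Thus $b_{n+1}^{-1}-b_n^{-1}\ge a_*^2$, and
$$\frac C{n+1}\ge b_n\ge\sum_{j=n}^{2n}\frac{a_j^2}{D_j}\ge\frac{a_*^2(n+1)}{D_{2n}}.$$
This proves $D_n\ge c(n+1)^2$.

For the upper bound take $\xi=(n\sqrt{D_n})^{-1/2}$, which tends to $0$. By (4), $\sum_{j<n}|\psi_j(i\xi)|\le1/2$, so the product in (5) is at least $1/2$. For large $n$, (4) and (5) give $2\xi\ge D_n\xi^3/24$, that is, $\sqrt{D_n}\le48n$.

By (1), $\varepsilon_{n+1}\le\frac{\gamma_n}2(1-a_n^2)\le\gamma_n\varepsilon_n$. Hence $\varepsilon_n\le(D_n/D_j)\varepsilon_j\le C\varepsilon_j$ for $n/2\le j\le n$. By (3) and (7), the sum of $\varepsilon_j$ over this range is bounded. So $\varepsilon_n\le C/(n+1)$.

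Finally, $B_n\le\sqrt{D_n}$, and Cauchy–Schwarz gives $1=(\sum_kkr_n(k))^2\le\varepsilon_n(B_n+1)$. ∎

## 3. Identification of the scaling limit

**Proposition 5.** *We have $D_n\sim\frac32n^2$, and $n\psi_n(p/n)\to p^2/(2+p)$ for $\operatorname{Re}p\ge0$.*

*Proof.* **Step 1: subsequential limits.** Each $\psi_n$ is $2$-Lipschitz. By (2)–(4), (7) and Lemma 4,
$$|\psi_{n+1}(p)-\psi_n(p)|\le C|p|^2,\qquad 0\le D_{n+1}-D_n\le C(n+1).$$
By Arzelà–Ascoli, every sequence of integers $L\to\infty$ has a subsequence along which
$$L\psi_{\lfloor Lt\rfloor}(p/L)\to\Psi(t,p),\qquad L^{-2}D_{\lfloor Lt\rfloor}\to\Delta(t),$$
locally uniformly in $t\ge0$ and $\operatorname{Re}p\ge0$. It suffices to show that $\Psi(t,p)=tp^2/(2+tp)$ and $\Delta(t)=\frac32t^2$.

The function $\Psi$ is continuous, is holomorphic in $\operatorname{Re}p>0$, and satisfies $|\Psi|\le\min(2|p|,Ct|p|^2)$. The function $\Delta$ is nondecreasing and locally Lipschitz, with $ct^2\le\Delta(t)\le Ct^2$. By (2) and (3),
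$$\frac{\psi_{n+1}}{D_{n+1}}-\frac{\psi_n}{D_n}=\frac{\psi_n^2-a_n^2p^2}{2D_n}.$$
Summing and passing to the limit, we obtain
$$\partial_t\Big(\frac\Psi\Delta\Big)=\frac{\Psi^2-p^2}{2\Delta}\qquad(t>0). \tag{8}$$
Since $\sum_{j<\lfloor Lt\rfloor}|\psi_j(i\xi/L)|\le Ct^2\xi^2$, identity (5) gives the boundary condition
$$\lim_{t\downarrow0}\frac{\operatorname{Im}\Psi(t,i\xi)}{\Delta(t)}=\frac{\xi^3}6 . \tag{9}$$
The right side of (6) has modulus at most $2\varepsilon_n$, so
$$|p-\Psi(t,p)|\le\min(3|p|,C/t). \tag{10}$$
For real $p>0$, the right side of (6) is at most $\varepsilon_n\le\log\gamma_n+C(n+1)^{-2}$. Hence
$$\int_{t_0}^t(p-\Psi(s,p))\,ds\le\log\frac{\Delta(t)}{\Delta(t_0)}\qquad(0<t_0\le t,\ p>0). \tag{11}$$

**Step 2: linearisation.** Put
$$u(t,p)=\exp\Big(-\frac12\int_0^t\Psi(s,p)\,ds\Big),\qquad v=-\frac{\Psi u}{2\Delta}.$$
By (8), with primes denoting derivatives in $t$,
$$u'=\Delta v,\qquad v'=\frac{p^2}{4\Delta}u. \tag{12}$$

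For every $p\in\mathbb C$, define another solution $(y,w)$ of (12) by
$$y(t)=\int_0^t\Delta(s)w(s)\,ds,\qquad w(t)=1+\frac{p^2}4\int_0^t\frac{y(s)}{\Delta(s)}\,ds. \tag{13}$$
Since $\Delta$ is nondecreasing, the first equation implies $|y(s)|/\Delta(s)\le\int_0^s|w|$. Picard iteration therefore shows that (13) has a unique solution with $w$ locally bounded on $[0,\infty)$. This solution is entire in $p$, and
$$|w(t)|\le\cosh(|p|t/2),\qquad |y(t)|\le t\Delta(t)\cosh(|p|t/2).$$

We need a sharper bound. Let $z_1=py/2$, $z_2=\Delta w$ and $R=|z_1|^2+|z_2|^2$. Almost everywhere, $z_1'=\frac p2z_2$ and $z_2'=\frac p2z_1+\frac{\Delta'}\Delta z_2$. Thus
$$R'=2\operatorname{Re}(p)\operatorname{Re}(\bar z_1z_2)+2\frac{\Delta'}\Delta|z_2|^2\le\Big(|\operatorname{Re}p|+2\frac{\Delta'}\Delta\Big)R.$$
At $t_0=1/|p|$, the Picard bounds give $\sqrt{R(t_0)}\le2\Delta(t_0)$. By Gronwall's inequality,
$$|p\,y(t,p)|\le4\Delta(t)\,e^{|\operatorname{Re}p|t/2}\qquad(|p|\ge1/t). \tag{14}$$

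**Step 3: a reflection formula.** Let $p=i\xi$. Then (12) has real coefficients, so $(\operatorname{Im}u,\operatorname{Im}v)$ solves it. As $t\downarrow0$ we have $u\to1$, and (9) gives $\operatorname{Im}u=O(t^3)$. Consequently
$$\operatorname{Im}v=-\frac{\operatorname{Im}\Psi\operatorname{Re}u+\operatorname{Re}\Psi\operatorname{Im}u}{2\Delta}\longrightarrow-\frac{\xi^3}{12}.$$
By uniqueness in (13), $\operatorname{Im}u=-\xi^3y/12$. Since $u(t,-i\xi)=\overline{u(t,i\xi)}$, this says
$$u(t,p)-u(t,-p)=\frac{p^3}6\,y(t,p)\qquad(p\in i\mathbb R). \tag{15}$$

**Step 4: Liouville's theorem.** Fix $t>0$. For $\operatorname{Re}p\ge0$ let
$$U(p)=e^{pt/2}u(t,p)=\exp\Big(\frac12\int_0^t(p-\Psi(s,p))\,ds\Big).$$
By (10), $|U(p)|\le e^{3/2}(1+t|p|)^C$. For $\operatorname{Re}p<0$ define
$$U(p)=e^{pt}U(-p)+\frac{p^3}6e^{pt/2}y(t,p).$$
By (15), $U$ is continuous across the imaginary axis, so it is entire by Morera's theorem. By (14), it also has polynomial growth in the left half-plane. Hence $U$ is a polynomial.

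For real $p\ge1/t$, use (10) on $(0,1/p)$ and (11) on $(1/p,t)$ to get
$$0<U(p)\le e^{3/2}\sqrt{\Delta(t)/\Delta(1/p)}\le Ctp.$$
So $U$ has degree at most one. As $p\downarrow0$ we have $u(t,p)=1+O(p^2)$, which forces $U(p)=1+pt/2$.

Thus $u(t,p)=(1+pt/2)e^{-pt/2}$ for all $t$, and $\Psi=-2u'/u=tp^2/(2+tp)$. The left side of (15) is now $p^3t^3/12+O(p^5)$. Hence $\int_0^t\Delta=y(t,0)=t^3/2$, and $\Delta(t)=\frac32t^2$. ∎

## 4. Proof of Theorem 1

We turn Proposition 5 into a local limit theorem by following the lines on which $n+k$ is constant. By (1), for $k\ge1$,
$$r_{n+1}(k)=\gamma_na_nr_n(k+1)+\frac{\gamma_n}2(r_n*r_n)(k+1),\qquad \gamma_na_n=1-\frac{\varepsilon_n^2}{1+a_n^2}.$$
Let $A_n=\prod_{j\ge n}\gamma_ja_j$ and $\beta_n=1/(2a_nA_n)$. By Lemma 4, $c\le A_n\le1$ and $\beta_n=\frac12+O(\frac1{n+1})$.

For integers $u\ge1$, set $w_n(u)=A_nr_n(u-n)$ if $n<u$, and $w_n(u)=w_{u-1}(u)$ if $n\ge u$. Then, for all $n$ and $u$,
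$$w_{n+1}(u)=w_n(u)+\beta_nT_n(u),\qquad T_n(u)=\sum_{\substack{v,v'>n\\ v+v'=u+n}}w_n(v)w_n(v'). \tag{16}$$
In particular $w_n(u)$ increases to a limit $W(u)$, and
$$\sum_{u>n}W(u)\le\varepsilon_n+\sum_{j\ge n}\beta_j\varepsilon_j^2\le\frac C{n+1}. \tag{17}$$

**A pointwise bound.** Let $J$ be a power of $2$, and sum $T_j(u)$ over $J-1\le j<2J-1$. In the resulting sum, the pair $(v,v')$ determines $j$, and one of $v,v'$ is at least $u/2$. Hence
$$\sum_{J-1\le j<2J-1}T_j(u)\le2\Big(\sum_{v\ge u/2}w_{2J}(v)\Big)\Big(\sum_{v'\ge J}W(v')\Big).$$
The second sum is at most $C/J$. The first is at most $CJ^2/u^3$:

* If $J\le u/8$, it is at most $\sum_{k\ge u/4}r_{2J}(k)\le(4/u)^3(D_{2J}+1)$.
* If $J>u/8$, it is at most $C/u$ by (17).

Sum over $J\le n$ and use $w_0(u)\le C/u^3$. This gives
$$w_n(u)\le\frac{C(n+1)}{u^3},\qquad r_n(k)\le\frac{C(n+1)}{(n+k)^3}. \tag{18}$$

**Equicontinuity.** For $j\ge1$, (17) and (18) give
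$$\sup_{v>j}w_j(v)\le Cj^{-2},\qquad \sum_{v>j}w_j(v)\le Cj^{-1}.$$
So $T_j\le Cj^{-3}$ and $0\le w_{j+1}-w_j\le Cj^{-3}$.

Both $T_j(u+1)$ and $T_{j+1}(u)$ are sums over $v+v'=u+j+1$. They differ by at most two terms, in which $v$ or $v'$ equals $j+1$, and by the replacement of $w_j$ with $w_{j+1}$. Therefore
$$|T_j(u+1)-T_{j+1}(u)|\le Cj^{-4}.$$
By telescoping, $|\sum_{j=m}^{n-1}(T_j(u+1)-T_j(u))|\le Cm^{-3}$ for $1\le m\le n$. Also $\sum_{j\ge m}|\beta_j-\frac12|T_j\le Cm^{-3}$. By (16), the function $w_n-w_m$ is thus $Cm^{-3}$-Lipschitz in $u$. Bounding $w_m$ by (18), we get
$$n^2|r_n(k)-r_n(k')|\le C\frac mn+C\Big(\frac nm\Big)^3\frac{|k-k'|}n\qquad(k,k'\ge1). \tag{19}$$

**Conclusion.** Let $f_n(x)=n^2r_n(1+\lfloor nx\rfloor)$. By (18), $f_n(x)\le C(1+x)^{-3}$. By (19) with $m=\lceil\delta n\rceil$ and $\delta$ arbitrarily small, the $f_n$ are asymptotically equicontinuous. So every subsequence has a further subsequence converging uniformly on $[0,\infty)$ to a continuous function $f$. By (6), Proposition 5 and dominated convergence,
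$$\int_0^\infty(1-e^{-px})f(x)\,dx=\frac{2p}{2+p}\qquad(p>0).$$
Hence $f(x)=4e^{-2x}$, and
$$\sup_{k\ge1}\big|n^2r_n(k)-4e^{-2k/n}\big|\to0,\qquad n\varepsilon_n\to2. \tag{20}$$

Since $1/G_n=\sum_k2^{-k}q_n(k)\in[a_n,1]$, we have $G_n\to1$. This proves the profile in Theorem 1. Summing it against $2^{-k}$ and $k2^{-k}$ gives the statements on $\mathbf P(X_n>0)$, $\mathbf E[X_n]$ and the conditional law. Finally, $G_n=\mathbf P(X_n=0)/a_n=1+2/n+o(1/n)$. ∎

We note one more consequence. Since $n^{-1}\sum_{k>Kn}k^2r_n(k)\le(D_n+1)/(Kn^2)\le C/K$, (20) gives $(B_n+1)/n\to\int_0^\infty4x^2e^{-2x}dx=1$. Therefore
$$D_n\sim\tfrac32n^2,\qquad \kappa_n\sim\tfrac32n. \tag{21}$$

## 5. A variance inequality

This section compares the leaves with the vertices at macroscopic heights. For a function $F$ of the labelled tree of height $n$, write
$$\langle F\rangle_n=\mathbf E[2^{X_n}F]/G_n,\qquad \widehat{\mathbf E}_n[F]=\langle X_nF\rangle_n .$$
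As $q_n$ has mean $1$, $\widehat{\mathbf E}_n$ is the expectation under a probability measure $\widehat{\mathbf P}_n$.

We treat two cases together: either *marked* means red and $\sigma=0$, or *marked* means open and $\sigma=1$. In both cases, a descendant of $v$ is marked exactly when $v$ is marked and the descendant is marked within the subtree of $v$.

Put $\|F\|_n^2=\langle(X_n+\sigma)F^2\rangle_n$. For a function $F$ of trees of height $j\le n$, let $S_n$ be the sum of $F$ over the subtrees rooted at marked vertices of height $j$.

**Lemma 6.** *If $\|F\|_j<\infty$ and $\langle(X_j+\sigma)F\rangle_j=0$, then $\|S_n\|_n^2\le(D_n/D_j)\|F\|_j^2$.*

*Proof.* Let $(X',S')$ and $(X'',S'')$ be the values of $(X_n,S_n)$ in the two subtrees of the root of a tree of height $n+1$. For $d=1,2$,
$$(X_{n+1}+\sigma)2^{X_{n+1}}S_{n+1}^d=(X'+X''-1+\sigma)\,2^{X'+X''-1}(S'+S'')^d.$$
This is clear if $X'+X''+\sigma\ge2$. If $X'+X''+\sigma=1$, both sides vanish. If $X'=X''=\sigma=0$, then $S'=S''=0$ and both sides vanish again.

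Let $e_n=\langle(X_n+\sigma)S_n\rangle_n$, $s_n=\langle S_n\rangle_n$ and $V_n=\|S_n\|_n^2$. Independence of the two subtrees and $\langle X_n-1\rangle_n=0$ give
$$e_{n+1}=\gamma_ne_n,\qquad V_{n+1}=\gamma_n\big(V_n+2e_ns_n-(1+\sigma)s_n^2\big). \tag{22}$$
All terms are finite by induction, because $X_n+\sigma\ge1$ whenever $S_n\ne0$. So (22) holds for any $F$ with $\|F\|_j<\infty$. If $e_j=0$, then every $e_n$ vanishes, so $V_{n+1}\le\gamma_nV_n$. Now use (3). ∎

Let $(Y_{n,j})$ denote any one of the three arrays
$$(\kappa_jM_{n,j}),\qquad (D_jN_{n,j}),\qquad (\tfrac12D_jO_{n,j}).$$

**Lemma 7.** *For $0\le j\le i\le n$, we have $\widehat{\mathbf E}_n[(Y_{n,j}-Y_{n,i})^2]\le C(n+1)^2(i+1)^2$.*

*Proof.* Let $K_{n,j}$ count the marked vertices at height $j$. Taking $F=1$ in (22) gives $e_i=(1+\sigma)D_i/D_j$ and
$$\|K_{i,j}\|_i^2\le(1+\sigma)\frac{D_i}{D_j}\Big(1+2\sum_{l=j}^{i-1}s_l\Big).$$
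Here $s_j\le1$. Since $K_{j+1,j}\le2$ vanishes when both children of the root have value zero, $s_{j+1}\le\gamma_j(1-a_j^2)\le2\gamma_j\varepsilon_j$. Also $s_{l+1}\le\gamma_ls_l$, because $2^{X_{l+1}}S_{l+1}\le2^{X'+X''-1}(S'+S'')$. Thus $s_l\le2\varepsilon_jD_l/D_j$ for $l>j$, and Lemma 4 gives
$$\|K_{i,j}\|_i\le C\qquad(j\le i\le2j+1).$$

For $1\le i\le n$ and $j=\lfloor i/2\rfloor$, apply Lemma 6 at height $i$ to the centred function $D_jK_{i,j}-D_i$. We obtain
$$\|D_jK_{n,j}-D_iK_{n,i}\|_n\le C\sqrt{D_nD_i}\le Cni.$$
Halving repeatedly and summing the geometric series gives
$$\|D_iK_{n,i}-D_0K_{n,0}\|_n\le Cni.$$
Since $\widehat{\mathbf E}_n[F^2]\le\|F\|_n^2$, this proves the lemma for $N$ and $O$.

For $M$, apply Lemma 6 with $\sigma=0$ to $F=X_j-(B_j+1)$. This function is centred and has $\|F\|_j^2\le D_j+1$. Multiplying by $\kappa_j\le C(j+1)$ yields
$$\|\kappa_jM_{n,j}-D_jN_{n,j}\|_n\le C(n+1)(j+1).$$
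The claim for $M$ now follows from the claim for $N$. ∎

## 6. Proof of Theorem 2 (i) and (ii)

Given all values at heights at least $j$, the subtrees rooted at height $j$ are independent, each conditioned on its root value. By (1), a red vertex of value $k$ at height $j+1$ has children with values $(i,k+1-i)$, where $1\le i\le k$, with probability
$$\frac{\gamma_j\,r_j(i)\,r_j(k+1-i)}{2r_{j+1}(k)}=\frac{2+o(1)}{j^2}. \tag{23}$$
By (20), the estimate is uniform over $1\le i\le k\le Kj$, for each fixed $K$.

Assign the time $(n-j)/n$ to the step from height $j+1$ to height $j$. Record each cut by its time and by its position, divided by $n$, in the population laid end to end.

Fix $T<1$ and $l\ge0$. Consider a list $(t_i,y_i)_{i\le l}$ with coordinates in $n^{-1}\mathbb Z$, such that $0<t_1<\dots<t_l\le T$ and each $y_i$ is interior to a cell. Along this history, the rescaled total mass at time $t$ is $m(t)+o(1)$, where
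$$m(t)=x+t+\sum_i(t-t_i)^+ .$$
Each vertex that is cut contributes the factor (23) to the probability of the history. Each other red vertex $v$ at height $j+1$ contributes $1-(2+o(1))X(v)/j^2$. So, uniformly, the probability that this is exactly the list of cuts up to time $T$ is
$$(1+o(1))\,n^{-2l}\,\exp\Big(-\int_0^T\frac{2m(t)}{(1-t)^2}dt\Big)\prod_{i=1}^l\frac2{(1-t_i)^2}.$$

Apart from the factor $(1+o(1))n^{-2l}$, this is the density of the list of cuts of the DR process, on the region $0<y_i<m(t_i)$. Only $O(n^{2l-1})$ lattice points are excluded because some $y_i$ is an endpoint of a cell. The limiting densities, summed over $l$, have total mass $1$. By Riemann sums, the list of cuts up to time $T$ therefore converges in law. In particular, the probability of two simultaneous cuts before $T$ tends to $0$.

As $T$ is arbitrary, the whole sequence of cuts, padded with $(1,0)$, converges in law in the product topology. By Skorokhod's representation theorem we may assume that it converges almost surely. We then sample each labelled tree conditionally on its sequence of cuts. This is the coupling in Theorem 2.

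The limiting cut times increase strictly to $1$, and almost surely no limiting cut falls on an endpoint of a cell. Growing and cutting are continuous operations, so (i) follows. Moreover, for fixed $T$ and large $n$, the discrete and continuous genealogies up to time $T$ have the same shape, and their edge lengths converge. Each tree lies within distance $1-T+1/n$ of its truncation at time $T$. This proves (ii) for the red tree.

Let $h=n-\lfloor nT\rfloor$. At heights at least $h$, at most $nN_{n,h}$ vertices have value zero and a red parent. Given the labelled red tree, such a vertex at height $j$ has a nonzero child with probability
$$\frac{2\mathbf P(X_{j-1}=0)\mathbf P(X_{j-1}=1)}{\mathbf P(X_j=0)}\le\frac C{j^2}.$$
Since $N_{n,h}$ is tight, with probability tending to $1$ none of these vertices has a nonzero child. On that event:

$(\ast)$ *For $h-1\le j<n$, the open vertices at height $j$ are exactly the children of the red vertices at height $j+1$.*

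The truncated open tree is then within $1/n$ of the truncated red tree. This completes (ii). ∎

## 7. Proof of Theorem 2 (iii)

Fix $T\in(0,1)$ and put $h=n-\lfloor nT\rfloor$. We first transfer estimates from $\widehat{\mathbf P}_h$ to the conditioned tree. Constants $C_T$ may also depend on $\sup_nk_n/n$.

**Lemma 8.** *Let $\eta>0$, let $E$ be a set of labelled trees of height $h$, and let $n$ be large. Consider the event that $N_{n,h}\ge2$ and some red vertex $v$ at height $h$ has $X(v)\ge\eta n$ and has its subtree in $E$. Given $X_n=k_n$, this event has probability at most $C_T\eta^{-1}\widehat{\mathbf P}_h(E)$.*

*Proof.* If $N_{n,h}\ge2$, every red vertex at height $h$ descends from a cut, so its value is less than $k_n+n-h$. Fix an integer $i$ with $\eta n\le i<k_n+n-h$. Let $S_j$ count the red vertices of height $h$ and value $i$ in a tree of height $j$, and put $\ell_j(k)=\langle\mathbf 1_{X_j=k}S_j\rangle_j$.

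We have $\ell_h=r_h(i)\delta_i$ and $\ell_{j+1}(k)\le\gamma_j(q_j*\ell_j)(k+1)$. Therefore
$$\ell_n(k_n)\le\frac{D_n}{D_h}\,r_h(i)\,(q_h*\dots*q_{n-1})(k_n+n-h-i).$$
The argument of the convolution is positive, so at least one of the summands is positive. By a union bound and (18), the convolution is at most $\sum_{j\ge h}\sup_kr_j(k)\le C/h$.

Divide by $q_n(k_n)$, which is of order $n^{-2}$ by (20). Given $X_n=k_n$, the mean number of red vertices of height $h$ and value $i$ is thus at most
$$C_T\,n\,r_h(i)\le C_T\eta^{-1}\,i\,r_h(i).$$
Multiply by $\mathbf P(E\mid X_h=i)$ and sum over $i$. ∎

**Counts and masses.** Let $c_1(T),\dots,c_l(T)$ be the cells of $\mathbf c(T)$, where $l=\mathbf n_T$. For large $n$ they correspond to the red vertices $v_1,\dots,v_l$ at height $h$.

After rescaling time and mass by $1-T$, the descendants of $c_b(T)$ form a DR process. Let $\mathbf n_t^b$ and $\mathbf m_t^b$ be their number and total mass at time $t$. By Theorem A, there are variables $\zeta_b$ with $\sum_b\zeta_b=\zeta$ such that, in probability as $t\uparrow1$,
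$$\tfrac12(1-t)\mathbf m_t^b\to\zeta_b,\qquad \tfrac12(1-t)^2\mathbf n_t^b\to\zeta_b. \tag{24}$$

Let $Y_i^b$ be $Y_{h,i}$ evaluated on the subtree of $v_b$. Fix $t\in(T,1)$ and let $i=n-\lfloor nt\rfloor$. By Section 6 and (21), $Y_i^b/(3n^2)$ converges in probability to one of the two left sides in (24). For the array $O$, this uses $(\ast)$ with $t$ in place of $T$.

Now let $j=o(n)$ and $\theta>0$. Apply Lemma 8 to $E=\{|Y_{h,j}-Y_{h,i}|>\theta n^2\}$, and bound $\widehat{\mathbf P}_h(E)$ by Lemma 7. This gives
$$\limsup_n\mathbf P\Big(l\ge2,\ \max_b|Y_j^b-Y_i^b|>\theta n^2\Big)\le\mathbf P\Big(\min_b|c_b(T)|\le\eta\Big)+\frac{C_T(1-t)^2}{\eta\theta^2}.$$
Let $t\uparrow1$ and then $\eta\downarrow0$. Together with (24), we obtain
$$\max_b\big|Y_j^b/(3n^2)-\zeta_b\big|\to0\quad\text{in probability on }\{\mathbf n_T\ge2\}. \tag{25}$$
With probability tending to $1$ we have $Y_{n,j}=\sum_bY_j^b$; for $O$ this again uses $(\ast)$. Since $\mathbf P(\mathbf n_T\ge2)\to1$ as $T\uparrow1$, the second limit in (iii) follows.

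**Paths.** Cutting does not change a zigzag. Growing for a time $s$ inserts a tent of height $s/2$ at each nucleus. This preserves the two end values, does not lower the minimum, and raises the maximum by at most $s/2$.

Write $c_b(T)=(x_b^+,x_b^-)$ and put
$$z_b=\sum_{b'\le b}(x_{b'}^+-x_{b'}^-),\qquad \tau_b=\sum_{b'\le b}\zeta_{b'},\qquad \rho_T=\max_b|c_b(T)|+1-T.$$
For $t>T$, the path $H^t$ therefore stays within $\rho_T$ of $z_{b-1}$ on the interval that encodes the descendants of $c_b(T)$. It equals $z_l$ after the last such interval. By (24), these intervals converge in probability to $[\tau_{b-1},\tau_b]$. Passing to an almost surely convergent subsequence gives
$$|\mathbf H-z_{b-1}|\le\rho_T\ \text{ on }[\tau_{b-1},\tau_b],\qquad \mathbf H=z_l\ \text{ on }[\tau_l,\infty). \tag{26}$$

The same deterministic bound applies to
$$H_n(s)=n^{-1}Z_{\Pi_{n,j}}(3n^2s/\kappa_j).$$
By (i), $H_n$ stays within $\rho_T+o(1)$ of $z_{b-1}$ on the interval encoding the descendants of $v_b$, and it equals $z_l+o(1)$ after the last interval. By (25) for the array $M$, these intervals converge in probability to $[\tau_{b-1},\tau_b]$ on $\{\mathbf n_T\ge2\}$. By (26) and the uniform continuity of $\mathbf H$,
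$$\|H_n-\mathbf H\|_\infty\le2\rho_T+o_{\mathbf P}(1)\quad\text{on }\{\mathbf n_T\ge2\}. \tag{27}$$

It remains to see that $\rho_T\to0$. A cell of mass at least $2\eta$ in $\mathbf c(T)$ makes $H^T$ vary by $\eta$ within a time $\eta(1-T)/2$. Since $H^T\to\mathbf H$ uniformly in probability and $\mathbf H$ is uniformly continuous, $\rho_T\to0$ in probability. As $\rho_T$ is nonincreasing in $T$, it tends to $0$ almost surely. Letting $T\uparrow1$ in (27) completes the proof. ∎

## 8. Proof of Theorem 3

By (20), under $\widehat{\mathbf P}_n$ the variable $X_n/n$ converges in law to the density $4xe^{-2x}$. Given $X_n$, the tree has the same law under $\widehat{\mathbf P}_n$ as under $\mathbf P$. By Theorem 2 (i), for $s<t<1$, under $\widehat{\mathbf P}_n$,
$$(N_{n,n-\lfloor ns\rfloor},N_{n,n-\lfloor nt\rfloor})\Longrightarrow(\mathbf n_s,\mathbf n_t),$$
where the DR process has a random initial mass with that density. Lemma 7, (21) and Fatou's lemma give
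$$\mathbf E\big[((1-s)^2\mathbf n_s-(1-t)^2\mathbf n_t)^2\big]\le C(1-s)^2.$$
Letting $t\uparrow1$ and using Fatou's lemma again,
$$\mathbf E\big[((1-s)^2\mathbf n_s-2\zeta)^2\big]\le C(1-s)^2.$$
The right side is summable along $s=1-1/k$, so convergence is almost sure along that sequence. Since $\mathbf n_s$ is nondecreasing, $(1-s)^2\mathbf n_s\to2\zeta$ almost surely. By Fubini's theorem, this holds for Lebesgue-almost every initial mass.

Now start from an arbitrary cell. Given the time of the first cut, each of the two new masses has a density. By branching and scaling, the almost sure convergence holds for each of the two families of descendants, and hence for their sum. Since $\mathbf m_t=x+\int_0^t\mathbf n_s\,ds$, we also get $(1-t)\mathbf m_t\to2\zeta$ almost surely.

It follows that (24) holds almost surely for each fixed $T$. The argument for (27), applied to $H^t$, then gives
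$$\limsup_{t\uparrow1}\|H^t-\mathbf H\|_\infty\le2\rho_T\quad\text{almost surely}.$$
Let $T\uparrow1$ along a sequence. ∎
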